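# The Possible Cofinality Patterns of Substructures of $\aleph_\omega$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION.

Given $f:\omega\to\omega$, put
$$S_f=\{x\subseteq\aleph_\omega:(\forall n<\omega)\ \mathrm{cf}(x\cap\aleph_n)=\aleph_{f(n)}\},$$
where the cofinality of a set of ordinals is that of its order type. Call $S_f$ *stationary* if every structure on $\aleph_\omega$ in a countable language has an elementary substructure with universe in $S_f$. We determine for which $f$ this can happen.

Baumgartner [B] raised the problem for functions which are the identity up to some $n^*$ and are bounded by $n^*$. He settled the eventually constant case in ZFC. Liu and Shelah [LS] obtained several families of other bounded patterns, from pcf theory and from games on large ideals. In the later language of Foreman and Magidor [FM2], the problem asks which sequences of cofinality classes are mutually stationary. Two-valued patterns involving countable cofinality are treated in [CFM], and arbitrary stationary sets of one fixed cofinality by Ben-Neria [BN]. Adolf, Cox and Welch [ACW] proved lower bounds for two statements whose consistency they left open. One is that all patterns with two given nonzero values occur. The other is that some pattern tending to infinity, other than the identity, occurs.

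Unbounded patterns are transfer properties of Chang's type. Any one of them, apart from the identity, makes $\aleph_\omega$ a Jónsson cardinal. The consistency of this consequence is recent: Fernandes [Fe] gives a model in which $\aleph_\omega$ is Rowbottom. The pattern $0,0,1,2,3,\dots$ is the infinite Chang conjecture
$$(\dots,\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\dots,\aleph_2,\aleph_1,\aleph_0),$$
for which see [E2]. Foreman [F1] obtained its restriction to three cardinals from a 2-huge cardinal.

Say that $f$ is **admissible** if $f(0)=0$ and, for every $n$,
$$f(n+1)\le\max_{i\le n}f(i)\qquad\text{or}\qquad f(n+1)=f(n)+1 .$$
So old values may be repeated in any order, but a new value must come directly after its predecessor. Known arguments show that this is necessary (Proposition 2.1). Our main result is that there is no other restriction, even on all the patterns taken together.

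**Theorem 5.1.** *Assume GCH and that there is a huge cardinal. There is a forcing extension in which GCH holds and, for every $f:\omega\to\omega$, the set $S_f$ is stationary if and only if $f$ is admissible.*

**Corollary 5.1.** *The following hold together in that extension.*

1. *For all $n^*<\omega$ and all $f:\omega\setminus(n^*+1)\to n^*+1$, every structure on $\aleph_\omega$ has an elementary substructure $x\supseteq\aleph_{n^*}$ of size $\aleph_{n^*}$ with $\mathrm{cf}(x\cap\aleph_n)=\aleph_{f(n)}$ for all $n>n^*$.*
2. *If $s(0)=0$ and $s(n)\le s(n+1)\le s(n)+1$ for all $n$, then every structure on $\aleph_\omega$ has an elementary substructure $x$ with $|x\cap\aleph_n|=\aleph_{s(n)}$ for all $n$.*
3. *The infinite Chang conjecture holds and $\aleph_\omega$ is Rowbottom.*

We build the substructure from the bottom up by end-extensions, as in [LS] and [BN]. The difficulty is to increase its cardinality at a prescribed place. We begin with a structure which is small on the cardinals of interest, but whose size increases at each member of a much higher sequence of consecutive cardinals. A generic ultrafilter copies the first increase down to the place where it is wanted. This step needs a collapse which is generic over the structure. The key observation, Lemma 3.1, is that the extended structure automatically has a generic for the next larger collapse, so the step can be repeated. This is done in §3. The ultrafilters are produced in §4, and the model is assembled in §5.

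Several ideas are borrowed. From [Fe] we take the device of making an iteration of collapses an initial segment of its own image and collapsing the bottom cardinal last. The forcing in §4 descends from Woodin's construction of a dense ideal (see [F2]) and from Eskew's anonymous collapse [E1]. Eskew and Hayut [EH] obtained dense ideals on all successors of regular cardinals at once, and Claim 2 in §4 plays the part of their uniformization theorem. We need a two-cardinal version and a directed closed forcing, so we give a complete construction. Lifting an almost huge embedding through the bounded parts of a collapse goes back to Magidor [M]. Using a diamond sequence to meet many dense sets is an old technique; see for example [HLS].

## 2. PRELIMINARIES.

Stronger conditions are smaller. A poset is $\nu$-closed if decreasing sequences of length $<\nu$ have lower bounds, and similarly for $\nu$-directed closed. We write $\mathrm{Col}(\nu,Z)$ for the tree ${}^{<\nu}Z$ ordered by extension, and identify a generic filter on it with its union. The length of a sequence $p$ is $\mathrm{lh}(p)$. For iterations and lifted embeddings see [C].

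In §2 and §3, $\chi$ is a large regular cardinal and a *model* is an elementary submodel of $H(\chi)$. By Skolemization, if $S_f$ is stationary then every element of $H(\chi)$ belongs to a model $X$ with $X\cap\aleph_\omega\in S_f$. To prove $S_f$ stationary, it is enough to find a member closed under any given $F:{}^{<\omega}\aleph_\omega\to\aleph_\omega$.

The next result is essentially known. The last part of the proof is Shelah's argument from [S1, Ch. XIII]; see also [FM1] and [S2].

**Proposition 2.1.** *If $X$ is a model and $X\cap\aleph_\omega\in S_f$, then $f$ is admissible and $|X\cap\aleph_n|=\aleph_{\max_{i\le n}f(i)}$ for all $n$.*

**Proof.** Clearly $f(0)=0$. Let $m=\max_{i\le n}f(i)$ and suppose $|X\cap\aleph_n|=\aleph_m$. By elementarity, proper initial segments of $X\cap\aleph_{n+1}$ have size at most $\aleph_m$. So either $f(n+1)\le m$ and this set has size $\aleph_m$, or $f(n+1)=m+1$ and it has order type $\omega_{m+1}$. In the second case we must show that $f(n)=m$. Suppose $f(n)<m$.

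Take in $X$ a sequence $\langle A_\alpha:\alpha<\aleph_{n+1}\rangle$ of unbounded subsets of $\aleph_n$ with pairwise bounded intersections. For each $\beta\in X\cap\aleph_{n+1}$ there is $h_\beta:\beta\to\aleph_n$ in $X$ making the sets $A_\alpha\setminus h_\beta(\alpha)$ pairwise disjoint. Write $X\cap\aleph_n$ as an increasing union of sets $B_i$, $i<\omega_m$, each of size $<\aleph_m$.

Since $f(n)<m$, for each $\alpha\in X\cap\aleph_{n+1}$ some $A_\alpha\cap B_i$ is cofinal in $X\cap\aleph_n$. One $i$ works for $\aleph_m$ many $\alpha$, and these lie below some $\beta\in X\cap\aleph_{n+1}$. Then $h_\beta$ gives $\aleph_m$ disjoint nonempty subsets of $B_i$, a contradiction. $\square$

For a model $X$ and $A\subseteq B\in X$, let
$$X[A]=\{F(s):F\in X\text{ is a function on }{}^{<\omega}B,\ s\in{}^{<\omega}A\}.$$
We write $X(z)$ for $X[\{z\}]$.

**Lemma 2.1.** *$X[A]$ is the least model including $X\cup A$. If GCH holds and $\theta\in X$ is regular with $\theta>|B|+\aleph_0$, then $|X[A]\cap\theta|\le|X\cap\theta|+|A|$.*

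**Proof.** The first assertion follows from the Tarski–Vaught test. For the second, $X$ contains a list of length $\theta$ of all functions from ${}^{<\omega}B$ to $\theta$. $\square$

The following absorption lemma is standard [C, §14]. We recall the proof because our posets need not be separative.

**Lemma 2.2.** *Let $\nu<\theta$ be regular. A $\nu$-closed poset of size at most $\theta$ which forces $|\theta|=\nu$ is forcing equivalent to $\mathrm{Col}(\nu,\theta)$.*

**Proof.** Let $\dot F$ name a map from $\nu$ onto the generic filter. Below every condition there is an antichain of size $\theta$. We define $p_t$ for $t\in{}^{<\nu}\theta$ of successor length. For any $t$, consider the conditions which decide $\dot F(\mathrm{lh}(t))$ and lie below all $p_s$ with $s\subseteq t$. Let $\langle p_{t^\frown\alpha}:\alpha<\theta\rangle$ be a maximal antichain among them.

By closure, each level is a maximal antichain in the whole poset. Given a condition $r$, some $p_t$ forces $\dot F(i)=r$ for some $i$, and so forces $r$ into the generic filter. Thus the tree is dense in the completion. $\square$

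## 3. AN APPLICATION OF GENERIC ULTRAFILTERS.

GCH is assumed throughout this section.

**Definition 3.1.** (1) A model $X$ *has a generic for* $\mathrm{Col}(\nu,\theta)$ if $\nu,\theta\in X$ and some chain $h\subseteq X\cap\mathrm{Col}(\nu,\theta)$ meets every dense open subset of $\mathrm{Col}(\nu,\theta)$ which belongs to $X$.

(2) Let $\nu$ and $\theta>\nu^+$ be regular. $D(\nu,\theta)$ says that there are proper $\nu^+$-complete filters $U_p$ on $[\theta]^{\le\nu}$, for $p\in\mathrm{Col}(\nu,\theta)$, such that:

- each $U_p$ extends the club filter, and $q\le p$ implies $U_q\supseteq U_p$;
- for every $p$ and every $F:[\theta]^{\le\nu}\to\nu$ there is $q\le p$ such that $F$ is constant on a member of $U_q$.

In (1), $\bigcup h$ maps $X\cap\nu$ onto $X\cap\theta$. So these two sets have the same size when $\nu\le\theta$. Property (2) holds, for instance, if some normal fine $\nu^+$-complete ideal on $[\theta]^{\le\nu}$ has a dense copy of $\mathrm{Col}(\nu,\theta)$ in its quotient algebra.

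**Theorem 3.1.** *Let $\mu$ and $\eta$ be uncountable regular cardinals with $\lambda=\mu^{+\omega}<\eta$. Write $\mu_n=\mu^{+n}$, $\eta_n=\eta^{+n}$ and $\chi=\eta^{+\omega+1}$. Suppose:*

(a) *$D(\mu_n,\eta_m)$ holds for all $n,m<\omega$.*

(b) *For each $k<\omega$, every element of $H(\chi)$ belongs to a model $X\supseteq\mu_k$ which has a generic for $\mathrm{Col}(\mu_k,\eta_k)$ and satisfies $|X\cap\eta_i|=\mu_i$ for all $i\ge k$.*

*Then $\mathrm{Col}(\omega,\mu)$ forces that $S_f$ is stationary for every admissible $f$.*

Three lemmas are needed. The first involves no large cardinals.

**Lemma 3.1.** *Let $\kappa<\theta$ be uncountable regular cardinals in a model $X$. Suppose $z$ belongs to every club subset of $[\theta]^{<\kappa}$ which is in $X$. Then $X(z)$ has a generic for $\mathrm{Col}(|z|^+,\theta^+)$.*

**Proof.** Let $Z$ be the set of infinite members of $[\theta]^{<\kappa}$, so $|Z|=\theta$. For $y\in Z$ let $P_y=\mathrm{Col}(|y|^+,\theta^+)$, a subset of ${}^{<\kappa}\theta^+$. We construct $q_\xi\in\prod_{y\in Z}P_y$ for $\xi<\theta^+$ so that:

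(i) if $\zeta<\xi$, then $q_\zeta(y)\subseteq q_\xi(y)$ for club many $y$;

(ii) if $F(y)$ is dense in $P_y$ for every $y\in Z$, then there is $\xi$ such that $q_\xi(y)\in F(y)$ for club many $y$.

This suffices. Such a sequence can be taken in $X$. By (i), $\{q_\xi(z):\xi\in X\cap\theta^+\}$ is a chain contained in $X(z)$. Every dense subset of $P_z$ in $X(z)$ has the form $F(z)$ for some $F\in X$ as in (ii), so the chain meets it.

Let $E=\{\xi<\theta^+:\mathrm{cf}(\xi)=\kappa\}$. Gregory's theorem [G] says that $\theta^\kappa=\theta$ and $2^\theta=\theta^+$ imply $\diamondsuit(E)$. For $\xi\in E$ we have ${}^{<\kappa}\xi=\bigcup_{\zeta<\xi}{}^{<\kappa}\zeta$. So, by coding, there is a sequence $\langle d_\xi:\xi\in E\rangle$ such that for every $F:Z\to\mathcal P({}^{<\kappa}\theta^+)$, stationarily many $\xi\in E$ satisfy
$$d_\xi(y)=F(y)\cap{}^{<\kappa}\xi\quad\text{for all }y\in Z .$$

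Put $q_0(y)=\emptyset$. For $\xi>0$, fix a surjection $b:\theta\to\xi$. By (i) and normality of the club filter, $\{q_{b(\alpha)}(y):\alpha\in y\}$ is a chain for all $y$ in some club. Its union $u(y)$ belongs to $P_y$. If $\xi\in E$ and $u(y)$ has an extension in $d_\xi(y)\cap P_y$, let $q_\xi(y)$ be such an extension. Otherwise let $q_\xi(y)=u(y)$. Off the club put $q_\xi(y)=\emptyset$. This maintains (i).

Let $F$ be as in (ii). For each $\zeta<\theta^+$ there is $\zeta'<\theta^+$ such that, for all $y\in Z$:

- $q_\zeta(y)\in{}^{<\kappa}\zeta'$;
- every member of $P_y\cap{}^{<\kappa}\zeta$ has an extension in $F(y)\cap{}^{<\kappa}\zeta'$.

Choose $\xi\in E$ closed under $\zeta\mapsto\zeta'$ at which $d_\xi$ guesses $F$. At stage $\xi$, each $u(y)$ is a sequence of fewer than $\kappa$ ordinals below $\xi$. As $\mathrm{cf}(\xi)=\kappa$, its range is bounded in $\xi$. Hence it has an extension in $F(y)\cap{}^{<\kappa}\xi=d_\xi(y)$, and so $q_\xi(y)\in F(y)$. $\square$

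**Lemma 3.2.** *Assume $D(\nu,\theta)$. Let $X$ have a generic for $\mathrm{Col}(\nu,\theta)$, with $|X\cap\nu|<\nu$ and $|X\cap\theta^+|\le\nu$. Then there is $z\in[\theta]^\nu$ such that $X\cap\theta\subseteq z$, $X(z)\cap\nu=X\cap\nu$, and $X(z)$ has a generic for $\mathrm{Col}(\nu^+,\theta^+)$.*

**Proof.** Take the family of filters $U_p$ in $X$, and let $h$ be the generic chain. Since $X\cap\nu$ is bounded in $\nu$, the union $p^*=\bigcup h$ is a condition. The family $\mathcal U=X\cap\bigcup_{p\in h}U_p$ is included in $U_{p^*}$ and has size at most $|X\cap\theta^+|\le\nu$. So we may pick $z\in\bigcap\mathcal U$.

This $z$ lies in every club belonging to $X$. Hence $|z|=\nu$, $X\cap\theta\subseteq z$, and Lemma 3.1 applies with $\kappa=\nu^+$. Finally, let $F\in X$ map $[\theta]^{\le\nu}$ into $\nu$. There are $p\in h$ and $\alpha$ with $F^{-1}\{\alpha\}\in U_p$. Since $\alpha$ is definable from parameters in $X$, it is in $X$. Thus $F^{-1}\{\alpha\}\in\mathcal U$ and $F(z)=\alpha$. $\square$

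The third lemma handles a finite stretch of the pattern in which no new value appears. The notation is that of Theorem 3.1, and $\theta$ is one of the $\eta_m$.

**Lemma 3.3.** *Let $n<n'$, let $\sigma_i\in\{\mu_0,\dots,\mu_n\}$ for $n<i\le n'$, and put $\sigma=\sigma_{n'}$. Let $X\subseteq Y$ be models with $\mu\in X$ and $X\cap\sigma=Y\cap\sigma$. Suppose that $X$ has a generic for $\mathrm{Col}(\sigma,\theta)$ and that some $z\in Y$ of size at most $\mu_n$ includes $X\cap\theta$. Then there is $A\subseteq\mu_{n'}$ of size $|Y\cap\mu_n|$ such that $X'=X[A]$ satisfies:*

1. *$X'\cap\mu_n=Y\cap\mu_n$;*
2. *$\mathrm{cf}(X'\cap\mu_i)=\mathrm{cf}(Y\cap\sigma_i)$ for $n<i\le n'$;*
3. *$X'$ has a generic for $\mathrm{Col}(\mu_{n'},\theta)$.*

**Proof.** Let $\kappa=\mu_{n'}$. There are at most $\theta$ functions from ${}^{<\omega}\kappa$ to $\kappa$. So from $z$ we get a family $\mathcal F\in Y$ of at most $\mu_n$ such functions, containing all those in $X$. For $B\subseteq\kappa$ let $\mathrm{cl}(B)=\{F(s):F\in\mathcal F,\ s\in{}^{<\omega}B\}$. Fix in $X$ a map $\pi:\kappa\to{}^{<\sigma}\kappa$ which takes each value cofinally often.

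For $i=n',n'-1,\dots,n+1$ in turn, choose an increasing sequence $c_i:\sigma_i\to(\mu_{i-1},\mu_i)$ such that
$$\mu_i\cap\mathrm{cl}\Big(c_i(\zeta)\cup\bigcup_{l>i}\mathrm{ran}(c_l)\Big)\subseteq c_i(\xi)\qquad(\zeta<\xi<\sigma_i).$$
This is possible because the sets on the left have size $<\mu_i$. For $c=c_{n'}$ require also that $\pi(c(\xi))=c\restriction\xi$. By elementarity we can take all these sequences in $Y$. Put
$$A=(Y\cap\mu_n)\cup\bigcup_{n<i\le n'}c_i[Y\cap\sigma_i].$$

Then $X'\subseteq Y$, which gives (1). Let $\delta_i=\sup\mathrm{ran}(c_i)$. Since $X'\cap\kappa\subseteq\mathrm{cl}(A)$, we have $X'\cap\mu_i\subseteq Y\cap\delta_i$. By elementarity $c_i[Y\cap\sigma_i]$ is cofinal in $Y\cap\delta_i$. This gives (2).

For (3), let $P=\mathrm{Col}(\kappa,\theta)$. Let $Q$ be the tree of height $\sigma$ whose level $\xi$ consists of the inclusion preserving maps $q:{}^{<\xi}\kappa\to P$. It is closed under unions of chains of length $<\sigma$, and each node has at least one and at most $\theta$ immediate successors. So $X$ contains a continuous, level preserving tree map $\Pi:\mathrm{Col}(\sigma,\theta)\to Q$ which sends the immediate successors of each $p$ onto those of $\Pi(p)$. Preimages under $\Pi$ of dense open sets are dense open.

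Let $h$ be the generic chain for $X$, and put
$$h'=\{\Pi(p)(c\restriction\xi):p\in h,\ \xi\in X\cap\mathrm{lh}(p)\}.$$
This is a chain in $P$. It is contained in $X'$ because $c\restriction\xi=\pi(c(\xi))$.

Let $D\in X'$ be dense open in $P$. Write $D=F(s)$, where $s\in{}^{<\omega}A$ and $F\in X$ takes only dense open values. Choose $\xi_0\in Y\cap\sigma=X\cap\sigma$ with $\mathrm{ran}(s)\subseteq c(\xi_0)$. For $\gamma<\kappa$ the set $D_\gamma=\bigcap\{F(t):t\in{}^{<\omega}\gamma\}$ is dense open.

Consider the $q\in Q$ such that, for some $\xi\ge\xi_0$, $q$ is defined on ${}^{\xi+1}\kappa$ and $q(t)\in D_{t(\xi)}$ for all $t\in{}^{\xi+1}\kappa$. They form a dense open set in $X$. So some $\Pi(p)$ with $p\in h$ is among them, with a witness $\xi\in X$. Then $\Pi(p)(c\restriction(\xi+1))$ lies in $h'$ and in $D_{c(\xi)}\subseteq D$. $\square$

**Proof of Theorem 3.1.** Let $g$ be generic for $\mathrm{Col}(\omega,\mu)$. In $V[g]$ the ordinal $\mu$ is countable, $\mu_n=\aleph_n$ for $n\ge1$, and $\lambda=\aleph_\omega$. Fix in $V[g]$ an admissible $f$ and a function $F:{}^{<\omega}\lambda\to\lambda$, with name $\dot F\in H(\chi)$. We seek $x\in S_f$ closed under $F$. If $f$ is the identity, take $x=\lambda$. Otherwise let $k$ be largest such that $f$ is the identity on $k+1$.

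Say that a model $X$ of $V$ *fits up to $n$* if $\mu\cup\{\mu,\eta,\dot F\}\subseteq X$ and, in $V$,
$$\mathrm{cf}(X\cap\mu_i)=\mu_{f(i)}\quad\text{for all }i\le n .$$
Such an $X$ contains every condition, so $X\cap\lambda$ is closed under $F$. It therefore suffices to find $n_0<n_1<\cdots$ and models $X_0\subseteq X_1\subseteq\cdots$ such that $X_t$ fits up to $n_t$ and $X_{t+1}\cap\mu_{n_t}=X_t\cap\mu_{n_t}$. We then take $x=\lambda\cap\bigcup_tX_t$. The sequence is chosen in $V[g]$, but each step depends on a finite part of $f$ and is carried out in $V$.

For a value $m$ of $f$, let $r_m$ be the least $n$ with $f(n)=m$.

*Case 1: $f$ is unbounded.* By admissibility all the $r_m$ exist, they increase, $f(i)\le m$ for $i<r_{m+1}$, and $f(r_{m+1}-1)=m$. Also $r_k=k$, and $r_m>m$ for $m>k$.

Call $X$ *$(n,m)$-good* if it fits up to $n$, has a generic for $\mathrm{Col}(\mu_n,\eta_m)$, and satisfies $|X\cap\eta_i|=\mu_i$ for all $i\ge m$. Note that then $|X\cap\mu_n|=\mu_m$. Hypothesis (b) gives a $(k,k)$-good model. Let $X$ be $(n,m)$-good, where $m\ge k$ and $n=r_m$. Put $n'=r_{m+1}-1$. We extend $X$ to an $(n'+1,m+1)$-good model without changing $X\cap\mu_n$.

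First we find an $(n',m)$-good extension $X'$. If $n'=n$, take $X'=X$. Otherwise we use Lemma 3.3 with $\theta=\eta_m$ and $\sigma_i=\mu_{r_{f(i)}}$. Since $f(n')=m$, we have $\sigma=\mu_n$. The model $Y$ is chosen as follows.

- If $m=k$, let $Y=H(\chi)$ and $z=X\cap\eta_k$.
- If $m>k$, then $|X\cap\eta_m^+|=\mu_{m+1}\le\mu_n$. Let $z$ be given by Lemma 3.2 and let $Y=X(z)$.

In both cases $Y\cap\mu_n=X\cap\mu_n$, so $\mathrm{cf}(Y\cap\sigma_i)=\mu_{f(i)}$. The resulting $X'$ is $(n',m)$-good; the sizes at the $\eta_i$ are unchanged by Lemma 2.1.

Next, as $m+1\le n'$, Lemma 3.2 applies to $X'$ with $\nu=\mu_{n'}$ and $\theta=\eta_m$. It gives $X''=X'(z')$ which has a generic for $\mathrm{Col}(\mu_{n'+1},\eta_{m+1})$ and satisfies $X''\cap\mu_{n'}=X'\cap\mu_{n'}$. By Lemma 2.1, $|X''\cap\eta_i|=\mu_i$ for $i\ge m+1$. Hence
$$|X''\cap\mu_{n'+1}|=|X''\cap\eta_{m+1}|=\mu_{m+1}.$$
The proper initial segments of $X''\cap\mu_{n'+1}$ have size at most $|X''\cap\mu_{n'}|=\mu_m$. So its order type is $\mu_{m+1}$, and $X''$ is $(n'+1,m+1)$-good.

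*Case 2: $f$ is bounded by $k$.* Choose $l\le k$ and $k<n_0<n_1<\cdots$ with $f(n_t)=l$ for all $t$. Take a model $X$ of size $\mu_l$ which contains $\mu,\eta,\dot F$ and is closed under sequences of length $<\mu_l$. A recursion of length $\mu_l$ shows that $X$ has a generic for $\mathrm{Col}(\mu_l,\eta)$. Apply Lemma 3.3 with $n=k$, $n'=n_0$, $Y=H(\chi)$ and $\sigma_i=\mu_{f(i)}$. This gives $X_0\supseteq\mu_k$ of size $\mu_k$ which fits up to $n_0$ and has a generic for $\mathrm{Col}(\mu_{n_0},\eta)$.

Given $X_t$ with the corresponding properties, let $Y=X_t(z)$ come from Lemma 3.2 with $\nu=\mu_{n_t}$ and $\theta=\eta$. Apply Lemma 3.3 with $n=n_t$ and $n'=n_{t+1}$, taking $\sigma_i=\mu_{f(i)}$ for $i<n'$ and $\sigma_{n'}=\mu_{n_t}$. Since $\mathrm{cf}(Y\cap\mu_{n_t})=\mu_l$, this gives $X_{t+1}$. Note that in this case $x\supseteq\mu_k$.

*Case 3: $f$ is any other bounded function.* Work in $V[g]$. Let $m=\max f$ and $n=r_m$. Define admissible functions $f'$ and $f''$ by
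$$f'(i)=f(i),\quad f''(i)=i\qquad(i\le n),$$
$$f'(i)=m+i-n,\quad f''(i)=r_{f(i)}\qquad(i>n).$$
By Case 2 there is $y\in S_{f''}$ closed under $F$ with $\aleph_n\subseteq y$. By Case 1 there is a model $X$ containing $y$ and $F$ with $X\cap\aleph_\omega\in S_{f'}$. Let $x=X\cap y$. It is closed under $F$ and agrees with $X$ below $\aleph_n$. For $i>n$, $X$ contains an increasing cofinal map from $\aleph_{r_{f(i)}}$ into $y\cap\aleph_i$. Therefore
$$\mathrm{cf}(x\cap\aleph_i)=\mathrm{cf}(X\cap\aleph_{r_{f(i)}})=\aleph_{f(i)}.\qquad\square$$

## 4. A COLLAPSE WHICH PRODUCES THE FILTERS.

For inaccessible $\kappa<\Theta$, write $AH(\kappa,\Theta)$ if $\kappa$ is almost huge with target $\Theta$. This means that there is an elementary $e:V\to M$ with critical point $\kappa$, $e(\kappa)=\Theta$ and ${}^{<\Theta}M\subseteq M$. By [K, 24.11] it is equivalent to the existence of a certain coherent sequence of normal measures on the sets $[\gamma]^{<\kappa}$, $\gamma<\Theta$. So it depends only on $V_{\Theta+1}$. Taking the direct limit of the ultrapowers, we may assume that $|e(\alpha)|\le\Theta$ for all $\alpha<\Theta$. The relation is preserved by forcing of size $<\kappa$.

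**Theorem 4.1.** *Assume GCH. For regular uncountable $\nu$ and inaccessible $\kappa>\nu$ there is a poset $\mathbb C(\nu,\kappa)\subseteq V_\kappa$, uniformly definable over $V_\kappa$ from $\nu$, with the following properties.*

1. *It is $\nu$-directed closed, and forces GCH and $\kappa=\nu^+$.*
2. *Suppose $AH(\kappa,\Theta)$ and $\kappa<\eta<\Theta$. Let $\dot{\mathbb R}$ name a $\kappa$-directed closed poset of size at most $\eta$ which forces that GCH holds and $\eta$ is regular. Then $\mathbb C(\nu,\kappa)*\dot{\mathbb R}*\dot{\mathbb C}(\eta,\Theta)$ forces $D(\nu,\eta)$.*

**Remark.** The poset adds generics for smaller collapses which agree with one another on final segments, and it imposes almost no further structure on them. This is what allows a generic for $\mathbb C(\nu,\Theta)$ over $M$ to be constructed from a generic for $\mathbb C(\eta,\Theta)$, once $\eta$ has been collapsed.

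Fix $\nu$. The outer models considered below have no new sequences of ordinals of length $<\nu$. Let $\mathbb K_\alpha=\mathrm{Col}(\nu,\mathcal P(\alpha))$, computed in $V$. An *$\alpha$-generic* is a $V$-generic sequence for $\mathbb K_\alpha$.

For a sequence $g$ of sets, $g|\beta$ is the sequence $\xi\mapsto g(\xi)\cap\beta$. If $\mathrm{lh}(u)\le\mathrm{lh}(g)$, then $u\star g$ is $g$ with its first $\mathrm{lh}(u)$ terms replaced by those of $u$. If $g$ is an $\alpha$-generic, $\beta\le\alpha$ and $u\in\mathbb K_\beta$, then $u\star(g|\beta)$ is a $\beta$-generic. We say that sequences of this form *cohere with* $g$.

**Definition 4.1.** We define *nodes* $N$, by recursion on their *width* $w(N)$, together with *systems*.

A system is a function $a$ in an outer model whose domain is a set of nodes, such that for each $N\in\mathrm{dom}(a)$,
$$a(N)\text{ is a }w(N)\text{-generic}\quad\text{and}\quad N[a(N)]\subseteq a .$$
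It is *below $\alpha$* if all its nodes have width $<\alpha$. It coheres with $g$ if all its values do.

A node of width $\alpha$ is a pair $N=(\alpha,\dot a)$, where $\dot a$ is a nice $\mathbb K_\alpha$-name forced to be a system below $\alpha$ which coheres with the generic $\dot g$. For an $\alpha$-generic $g$ we put
$$N[g]=\dot a^g\cup\{(N,g)\}.$$
This is a system cohering with $g$.

The conditions of $\mathbb C=\mathbb C(\nu,\kappa)$ are the pairs $(N,p)$ with $N$ a node of width $<\kappa$ and $p\in\mathbb K_{w(N)}$. We put $(N',p')\le(N,p)$ if there is $u\supseteq p$ in $\mathbb K_{w(N)}$, with $\mathrm{lh}(u)=\mathrm{lh}(p')$, such that
$$p'\Vdash_{\mathbb K_{w(N')}}\ \big(N,\ u\star(\dot g|w(N))\big)\in N'[\dot g].$$
We call $u$ the *witness*. It is determined by $N'$, $p'$ and $N$. A greatest condition is adjoined formally.

When speaking of nice names, we identify a system $a$ with $\{(N,\xi,x):a(N)(\xi)=x\}$, a subset of a ground model set. So there are fewer than $\kappa$ nodes of each width, and $\mathbb C\subseteq V_\kappa$.

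The order is transitive. Indeed, suppose $(N'',p'')\le(N',p')$ has witness $u'$ and $(N',p')\le(N,p)$ has witness $u$. By the definition of a system,
$$(N'',p'')\le(N,p)\quad\text{with witness}\quad u\star(u'|w(N)).\tag{1}$$

A condition $(N,p)$ is *true in* a system $a$ if $N\in\mathrm{dom}(a)$ and $p\subseteq a(N)$.

**Lemma 4.1.** (a) *If $g$ is a $w(N)$-generic, the conditions true in $N[g]$ are exactly those above some $(N,g\restriction\xi)$.*

(b) *Let $D\subseteq\mathbb C$ be directed with $|D|<\nu$, and let $\xi=\sup\{\mathrm{lh}(p):(N,p)\in D\}$. Then $D$ has lower bounds $(N^*,p^*)$ with $\mathrm{lh}(p^*)=\xi$ and $w(N^*)$ arbitrarily large below $\kappa$.*

**Proof.** (a) One direction is immediate. Conversely, if $(N_0,p_0)$ is true in $N[g]$, then $N[g](N_0)=u\star(g|w(N_0))$ for some $u\supseteq p_0$. A long enough $g\restriction\xi$ forces this equation, and then $(N,g\restriction\xi)\le(N_0,p_0)$.

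(b) Let $(N,p)\in D$. By (1), the witnesses for $(N',p')\le(N,p)$, as $(N',p')$ ranges over $D$, form a chain. Its union $u_N$ has length $\xi$ and does not depend on $p$. If $(N',p')\le(N,p)$ in $D$ has witness $u$, then (1) also gives $u_N=u\star(u_{N'}|w(N))$.

Fix $\alpha<\kappa$ above all widths occurring in $D$. For any $\alpha$-generic $g$, it follows that the systems $N[u_N\star(g|w(N))]$ are directed under inclusion. Their union is a system below $\alpha$ cohering with $g$. Let $\dot a$ name it, and let $N^*=(\alpha,\dot a)$. For any $p^*\in\mathbb K_\alpha$ of length $\xi$, the condition $(N^*,p^*)$ is below each $(N,p)\in D$, with witness $u_N$. $\square$

**Lemma 4.2.** *For every dense $D\subseteq\mathbb C$ and every $\alpha<\kappa$ there is $\beta=\beta(D,\alpha)\in(\alpha,\kappa)$ with the following property. Let $g$ be a $\gamma$-generic with $\gamma\ge\beta$, and let $a\in V[g|\alpha]$ be a system below $\alpha$ which coheres with $g$. Then there is $(N,p)\in D$ with $w(N)<\beta$ and*
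$$a\subseteq N[p\star(g|w(N))].$$

**Proof.** For each condition $(N_0,q)$ with $w(N_0)=\alpha$, choose an extension in $D$. Let $\beta$ exceed the widths of all these extensions.

Given $a$ and $g$, take a name for $a$, and change it to a name for $\emptyset$ wherever it fails to name a system below $\alpha$ cohering with $\dot g$. This gives a node $N_0$ of width $\alpha$ with $a\subseteq N_0[g|\alpha]$. The witnesses of the chosen extensions of the conditions $(N_0,q)$ form a dense subset of $\mathbb K_\alpha$. So one of them, $u$, is an initial segment of $g|\alpha$. Let $(N,p)\in D$ be the corresponding extension. Since $\mathrm{lh}(u)=\mathrm{lh}(p)$, the system $N[p\star(g|w(N))]$ gives $N_0$ the value $u\star(g|\alpha)=g|\alpha$. It therefore includes $a$. $\square$

**Lemma 4.3.** *Let $G\subseteq\mathbb C$ be generic. Then $G$ is the set of conditions true in a system $A$ which is the directed union of the systems $N[A(N)]$. Every $\nu$-sequence of ordinals in $V[G]$ belongs to some $V[A(N)]$.*

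**Proof.** For $N$ occurring in $G$, let $g_N=\bigcup\{p:(N,p)\in G\}$. These $p$ form a chain, since any two are extended by a common witness. If $(N',p')\le(N,p)$ has witness $u$ and $u\subseteq v\in\mathbb K_{w(N)}$, then $(N',p'\star v)\le(N,v)$. Hence, by density, $g_N$ is a $w(N)$-generic.

If also $(N',p')\in G$, then (1) gives $g_N=u\star(g_{N'}|w(N))$, so $N[g_N]\subseteq N'[g_{N'}]$. Let $A=\bigcup_NN[g_N]$. The first assertion now follows from Lemma 4.1(a).

For the second, fix a condition $(N,p)$, and let $D_i$ be the dense set deciding the $i$-th term of the sequence. Define a continuous sequence $\langle\beta_i:i\le\nu\rangle$ by $\beta_0=w(N)+1$ and $\beta_{i+1}=\beta(D_i,\beta_i)$. Fix a well-ordering of $\mathbb C$.

Given a $\beta_\nu$-generic $g$, define increasing systems $a_i$ below $\beta_i$. Start with $a_0=N[p\star(g|w(N))]$ and take unions at limits. Let $a_{i+1}=N'[p'\star(g|w(N'))]$, for the least $(N',p')\in D_i$ with $w(N')<\beta_{i+1}$ such that this system includes $a_i$. The recursion up to $i$ can be carried out in $V[g|\beta_i]$, so Lemma 4.2 applies at every step.

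Let $N^*=(\beta_\nu,\dot a_\nu)$. Then $(N^*,p)\le(N,p)$. If $(N^*,p)\in G$, then the conditions true in $N^*[g_{N^*}]$ belong to $G$ and meet every $D_i$. So the sequence is in $V[g_{N^*}]$. $\square$

**Proof of Theorem 4.1.** Directed closure is Lemma 4.1(b). The widths occurring in $G$ are unbounded in $\kappa$, so every $\alpha<\kappa$ gets size at most $\nu$. By Lemma 4.3, $\kappa=\nu^+=2^\nu$ in $V[G]$. GCH holds elsewhere by closure and because $|\mathbb C|=\kappa$. This proves (1).

For (2), let $G*R*G'$ be generic, let $A$ be the system of $G$, and put $W=V[G][R]$. Let $h$ be generic for $\mathrm{Col}(\nu,\eta)$ over $W[G']$, and put $V^*=W[G'][h]$. In $V^*$ we have $\Theta=\nu^+$.

We shall find in $V^*$ an ultrafilter $U$ on the subsets of $[\eta]^{\le\nu}$ in $W[G']$. It will contain all clubs of $W[G']$ and be closed under intersections of $\nu$-sequences from $W[G']$. Since $h$ is arbitrary, there is then a name $\dot U$ for such an ultrafilter. The filters $U_p=\{B:p\Vdash\check B\in\dot U\}$ witness $D(\nu,\eta)$.

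Let $\mathbb L_\alpha=\mathrm{Col}(\eta,\mathcal P(\alpha))^W$. Apply Lemma 4.3 in $W$ to $G'$, and restrict the values of its system. We get $W$-generics $g_\alpha$ for $\mathbb L_\alpha$, for $\eta\le\alpha<\Theta$, such that $g_\alpha|\beta$ and $g_\beta$ agree on a final segment of $\eta$ whenever $\beta<\alpha$. The models $W[g_\alpha]$ increase, and every $\eta$-sequence of ordinals in $W[G']$ lies in one of them. Applying this to names, we see that
$$\text{every $\nu$-sequence of ordinals in $V^*$ lies in some }W[g_\alpha][h].\tag{2}$$
Put $W_1=W[g_\eta][h]$ and $\theta=(\eta^+)^V=(\eta^+)^W$.

**Claim 1.** *There is an $\eta$-generic $b$ such that $V[b]=W_1$ and $A$ coheres with $b$.*

**Proof.** In $V$, let $\mathbb C^+$ consist of the triples $(N,p,s)$ with $(N,p)\in\mathbb C$, $s\in\mathbb K_\kappa$ and $\mathrm{lh}(s)=\mathrm{lh}(p)$. Put $(N',p',s')\le(N,p,s)$ if $s\subseteq s'$ and $(N',p')\le(N,p)$ with witness $p\star(s'|w(N))$. This is transitive by (1).

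The natural maps from $\mathbb C^+$ to $\mathbb C$ and to $\mathbb K_\kappa$ are projections. For the first, if $(N',p')\le(N,p)$ has witness $u$, take $s'=s\star u$. For the second, if $s'\supseteq s$, take $(N,\ p\star(s'|w(N)),\ s')$.

Let $\langle(N_i,p_i,s_i):i<\delta\rangle$ be decreasing, with $\delta<\nu$, and let $s=\bigcup_is_i$. Take any lower bound $(N^*,p^*)$ of the $(N_i,p_i)$, with witnesses $u_i$. By (1), $u_i$ extends $p_i\star(s|w(N_i))$, and for $i<j$ it agrees with $u_j|w(N_i)$ from $\mathrm{lh}(s)$ on. Extend $s$ to $s^*$ of length $\mathrm{lh}(p^*)$ by setting $s^*(\zeta)=\bigcup_iu_i(\zeta)$. Then $(N^*,p^*,s^*)$ is a lower bound in $\mathbb C^+$.

It follows that both quotients of $\mathbb C^+$ are $\nu$-closed. Over $G$, choose $(N^*,p^*)$ in $G$. Over a $\kappa$-generic, use Lemma 4.1(b) to make $s^*=s$.

By Lemma 2.2 in $W$, we can write $W[h]=W[G^+][h']$, where $G^+\times h'$ is generic for $(\mathbb C^+/G)\times\mathrm{Col}(\nu,\eta)$. Let $k$ be the $\kappa$-generic given by $G^+$. For $(N,p,s)\in G^+$ we have $A(N)=p\star(k|w(N))$. So $A$ coheres with $k$.

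Now $W_1=V[k][G^+][R][h'][g_\eta]$ is an extension of $V[k]$ by a $\nu$-closed forcing of size $\theta$ which collapses $\theta$ to $\nu$. By Lemma 2.2 again, $W_1=V[k][k']$ for some $k'$ generic over $V[k]$ for $\mathrm{Col}(\nu,\mathcal P([\kappa,\eta))^V)$. Put $b(\xi)=k(\xi)\cup k'(\xi)$. $\square$

**Claim 2.** *In $V^*$ there are an unbounded $E\subseteq\Theta$ and $\alpha$-generics $H_\alpha$, for $\alpha\in E$, such that $H_\alpha|\eta=b$, $V[H_\alpha]=W_1[g_\alpha]$, and $H_\beta$ coheres with $H_\alpha$ whenever $\beta<\alpha$.*

**Proof.** In $W_1$ fix a continuous increasing sequence $\langle t_i:i<\nu\rangle$ cofinal in $\eta$, with $t_0=0$. For $\eta<\alpha<\Theta$ let
$$Z_\alpha=\mathcal P([\eta,\alpha))^V,\qquad Y^i_\alpha=\big({}^{[t_i,t_{i+1})}\mathcal P([\eta,\alpha))\big)^W .$$
For $\beta\le\alpha$, intersecting with $\beta$ gives restriction maps $Z_\alpha\to Z_\beta$ and $Y^i_\alpha\to Y^i_\beta$. We denote these, and their termwise versions, by $|\beta$. Say that bijections $Y^i_\alpha\to Z_\alpha$ and $Y^i_\beta\to Z_\beta$ *agree* if they commute with restriction. The following holds in $W_1$.

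$(*)$ Let $\alpha>\theta$ be a cardinal and let $\beta^*<\alpha$. Any family of fewer than $\nu$ pairwise agreeing bijections $Y^i_\beta\to Z_\beta$, with $\beta\le\beta^*$, agrees with some bijection $Y^i_\alpha\to Z_\alpha$.

Indeed, $V$, $W$ and $W_1$ have the same sequences of ordinals of length $<\nu$. So the family induces a bijection $Y^i_\delta\to Z_\delta$, where $\delta$ is the supremum of the $\beta$ involved. All fibers of $Y^i_\alpha\to Y^i_\delta$ and of $Z_\alpha\to Z_\delta$ have size $\alpha^+$, and we match them one by one.

In $W_1$ let $T_\alpha$ be the tree $\bigcup_{i<\nu}\prod_{l<i}Y^l_\alpha$. By concatenation it is a dense subset of $\mathrm{Col}(\eta,\mathcal P([\eta,\alpha)))^W$. Hence
$$\tilde g_\alpha(i)=\langle g_\alpha(\xi)\setminus\eta:\ t_i\le\xi<t_{i+1}\rangle$$
defines a $W_1$-generic branch of $T_\alpha$, with $W_1[\tilde g_\alpha]=W_1[g_\alpha]$. For $\beta<\alpha$ we have $\tilde g_\beta=u\star(\tilde g_\alpha|\beta)$ for some $u\in T_\beta$.

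A *labelling* of $T_\alpha$ is a function $\Phi\in W_1$ which assigns to each $s\in T_\alpha$ a bijection $\Phi(s):Y_\alpha^{\mathrm{lh}(s)}\to Z_\alpha$. It induces an isomorphism, in $W_1$, of $T_\alpha$ with $\mathrm{Col}(\nu,Z_\alpha)$. We choose by recursion the members $\alpha$ of $E$ and labellings $\Phi_\alpha$ so that, for $\beta<\alpha$ in $E$,
$$\Phi_\alpha(\tilde g_\alpha\restriction i)\ \text{ and }\ \Phi_\beta(\tilde g_\beta\restriction i)\ \text{ agree for all large }i<\nu.\tag{3}$$
Then
$$H_\alpha(i)=b(i)\cup\Phi_\alpha(\tilde g_\alpha\restriction i)(\tilde g_\alpha(i))$$
is as required, because $W_1=V[b]$.

The first member of $E$ is any $W_1$-cardinal in $(\theta,\Theta)$, with any labelling. At a later stage, list the members chosen so far as $\langle\beta_l:l<\nu\rangle$, allowing repetitions, and let $\beta^*$ be their supremum. By (2) there is a $W_1$-cardinal $\alpha\in(\beta^*,\Theta)$ such that
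$$\langle(\beta_l,\Phi_{\beta_l},\tilde g_{\beta_l}):l<\nu\rangle\in W_1[\tilde g_\alpha].$$
In that model choose $u_l$ with $\tilde g_{\beta_l}=u_l\star(\tilde g_\alpha|\beta_l)$. Fix in $W_1$ a $T_\alpha$-name for the sequence of triples $(\beta_l,\Phi_{\beta_l},u_l)$. Each triple is an element of $W_1$.

For $s\in T_\alpha$ of length $i$, let $r(s)$ be the greatest $r\le i$ such that:

- $s$ decides the first $r$ triples;
- each of these decided triples $(\beta,\Phi,u)$ has $\beta\le\beta^*$, and $\Phi(u\star(s|\beta))$ is defined and is a bijection $Y^i_\beta\to Z_\beta$;
- these bijections agree pairwise.

Using $(*)$ in $W_1$, let $\Phi_\alpha(s)$ agree with all of them. By genericity, the induction hypothesis and the regularity of $\nu$, for each $r<\nu$ we have $r(\tilde g_\alpha\restriction i)\ge r$ for all large $i$. This gives (3). $\square$

Fix $e:V\to M$ witnessing $AH(\kappa,\Theta)$, with $|e(\alpha)|\le\Theta$ for $\alpha<\Theta$.

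**Claim 3.** *In $V^*$, $e$ extends to $e:W\to M_2$, where $M_2$ is closed under $\nu$-sequences in $V^*$.*

**Proof.** Since $V_\Theta\subseteq M$, we have $e(\mathbb C)=\mathbb C(\nu,\Theta)^V$. List its dense subsets in $M$ as $\langle D_i:i<\Theta\rangle$. We build increasing systems $a_i$, each below some ordinal $<\Theta$ and cohering with $H_\alpha$ for all large $\alpha\in E$. Start with $a_0=A$, as Claim 1 allows, and take unions at limits.

Given $a_i$, which has size at most $\nu$ in $V^*$, use (2) to find $\alpha\in E$ such that $a_i$ is below $\alpha$ and lies in $V[H_\alpha]$. For large $\gamma\in E$ we have $V[H_\alpha]=V[H_\gamma|\alpha]$. Lemma 4.2 for $\mathbb C(\nu,\Theta)$ then gives $(N,p)\in D_i$ with
$$a_i\subseteq a_{i+1}:=N[p\star(H_\gamma|w(N))].$$

By Lemma 4.1(a), the conditions true in $\bigcup_ia_i$ form a filter $G^*\supseteq G$. It is $M$-generic. Since $e$ fixes $\mathbb C$ pointwise, $e$ extends to a map $V[G]\to M_1=M[G^*]$.

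The widths occurring in $G^*$ are unbounded in $\Theta$, so every $H_\alpha$ is in $M_1$. By (2), each $\nu$-sequence of ordinals in $V^*$ is the value under some $H_\alpha$ of a name of size $<\Theta$, and this name is in $M$. Hence $M_1$ is closed under $\nu$-sequences in $V^*$.

In particular $e[R]\in M_1$. It is a directed subset of $e(\mathbb R)$ of size at most $\nu<e(\kappa)$, so it has a lower bound. In $V^*$, the poset $e(\mathbb R)$ is $\Theta$-closed and has at most $\Theta$ dense subsets in $M_1$. Build an $M_1$-generic $R^*$ containing the lower bound, and let $M_2=M_1[R^*]$. $\square$

It remains to extend $e$ to the models $W[g_\alpha]$ coherently. Let $\eta^*=\sup e[\eta]$. By the closure of $M_2$ we have $\eta^*<e(\eta)$, and
$$m_\alpha=\bigcup_{\xi<\eta}e(g_\alpha\restriction\xi)$$
is a condition in $e(\mathbb L_\alpha)$ of length $\eta^*$.

Order the pairs $(\alpha,p)$, where $\eta\le\alpha<\Theta$ and $p\in e(\mathbb L_\alpha)$, by putting $(\alpha',p')\le(\alpha,p)$ if $\alpha\le\alpha'$ and $p\subseteq p'|e(\alpha)$. This order is $\Theta$-closed in $V^*$: take unions term by term. Suppose $D\in M_2$ is dense in $e(\mathbb L_\beta)$. Then every pair has an extension $(\alpha,p)$ with $\alpha\ge\beta$ and $p|e(\beta)\in D$. There are only $\Theta$ such requirements, so one decreasing sequence meets them all. It yields $M_2$-generics $K_\alpha$ for $e(\mathbb L_\alpha)$ with $K_\alpha|e(\beta)=K_\beta$ for $\beta<\alpha$.

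The sequence $g^*_\alpha=m_\alpha\star K_\alpha$ is also $M_2$-generic. So $e$ extends to
$$e_\alpha:W[g_\alpha]\to M_2[g^*_\alpha],\qquad e_\alpha(g_\alpha)=g_\alpha^* .$$
Let $\beta<\alpha$, and write $g_\beta=u\star(g_\alpha|\beta)$ with $u\in\mathbb L_\beta$. Then $e_\alpha(g_\beta)=e(u)\star(g^*_\alpha|e(\beta))$, which agrees with $K_\beta$ from $\eta^*$ on. It also extends each $e(g_\beta\restriction\xi)$. So it equals $g^*_\beta$, and $e_\alpha$ extends $e_\beta$.

Every subset $B$ of $[\eta]^{\le\nu}$ in $W[G']$ lies in some $W[g_\alpha]$. Put
$$B\in U\iff e[\eta]\in e_\alpha(B).$$
Since $e[\eta]\in M_2$ and has size $\nu$ there, $U$ is an ultrafilter. Every $\nu$-sequence of such sets in $W[G']$ also lies in some $W[g_\alpha]$, and $e_\alpha$ has critical point $\kappa$. This gives the required completeness. Finally, $e[\eta]\cap e(\kappa)=\kappa$, and $e[\eta]$ is closed under $e_\alpha(F)$ for every $F:{}^{<\omega}\eta\to\eta$ in $W[g_\alpha]$. So $U$ contains all clubs of $W[G']$. $\square$

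## 5. AN APPLICATION OF A HUGE CARDINAL.

**Theorem 5.1.** *Assume GCH and that there is a huge cardinal. There is a forcing extension in which GCH holds and, for every $f:\omega\to\omega$, the set $S_f$ is stationary if and only if $f$ is admissible.*

**Remark.** The usual reverse Easton iteration forces GCH while preserving a huge cardinal. So the conclusion is consistent relative to a huge cardinal.

We use hugeness only through the following standard reflection argument.

**Lemma 5.1.** *If there is a huge cardinal, then there are a set $C$ of inaccessibles, inaccessibles $\rho<\gamma<\rho^*<\gamma^*$, and an elementary embedding*
$$J:(V_\gamma,\in,C\cap\gamma)\to(V_{\gamma^*},\in,C\cap\gamma^*)$$
*with critical point $\rho$ and $J(\rho)=\rho^*$, such that $C\cap\rho$ is unbounded in $\rho$, $C\cap(\rho,\gamma)$ is infinite, and $AH(\kappa,\Theta)$ holds for all $\kappa<\Theta$ in $C$.*

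**Proof.** Let $j:V\to M$ have critical point $\rho$, with $j(\rho)=\rho^*$ and ${}^{\rho^*}M\subseteq M$. Let $\mathcal V$ be the derived normal measure on $\rho$. Since $V_{\rho^*+1}\subseteq M$, the models $V$ and $M$ agree on $AH$ for targets up to $\rho^*$.

So $\{\kappa<\rho:AH(\kappa,\rho)\}\in\mathcal V$. For each $\kappa$ in this set, $\{\Theta<\rho:AH(\kappa,\Theta)\}\in\mathcal V$. A diagonal intersection gives $C_0\in\mathcal V$ all of whose increasing pairs satisfy $AH$. Then $j(C_0)$ has the same property in $M$, and hence in $V$. Therefore $C=j(j(C_0))$ has it in $M$. Also $C\cap\rho^*=j(C_0)$.

Choose $\gamma\in j(C_0)$ with $C\cap(\rho,\gamma)$ infinite, and let $J=j\restriction V_\gamma$, which is in $M$. The conclusion holds in $M$, and so by elementarity it holds in $V$. $\square$

**Proof of Theorem 5.1.** Fix objects as in Lemma 5.1. For each inaccessible limit point $\alpha\le\rho^*$ of $C$, let $\mu^\alpha_0=\alpha^{++}$, and let $\mu^\alpha_{n+1}$ be the next member of $C$ above $\mu^\alpha_n$. Let $\mathbb P$ be the Easton support iteration of length $\rho^*+1$ which is trivial except at these $\alpha$. At such an $\alpha$ it forces with $\mathbb Q_\alpha$, the full support iteration of the posets $\mathbb C(\mu^\alpha_n,\mu^\alpha_{n+1})$, $n<\omega$.

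The part of $\mathbb P$ before a step $\mathbb C(\nu,\kappa)$ has size at most $\nu$. The part from that step on is $\nu$-directed closed. So Theorem 4.1(1) and the usual factor arguments show that GCH holds at every stage. They also show that regular cardinals outside the intervals $(\mu^\alpha_n,\mu^\alpha_{n+1})$ remain regular.

We have $J(\mathbb P_{\rho+1})=\mathbb P$, and $J$ fixes $\mathbb P_\rho$ pointwise. Let $G_{\rho^*}$ be generic for $\mathbb P_{\rho^*}$. Then $J$ extends to a map $V_\gamma[G_\rho]\to V_{\gamma^*}[G_{\rho^*}]$. The pointwise image of the generic for $\mathbb Q_\rho$ lies in $V[G_{\rho^*}]$, and is a directed subset of $\mathbb Q_{\rho^*}$ of size $<\rho^*$. Force with $\mathbb Q_{\rho^*}$ below a lower bound of it, and call the resulting model $W$. In $W$, $J$ extends to an elementary embedding
$$J:V_\gamma[G_{\rho+1}]\to H(\gamma^*).$$

Work in $W$. Let $\mu_n=\mu^\rho_n$ and $\eta_n=\mu^{\rho^*}_n=J(\mu_n)$. Both are sequences of consecutive regular cardinals. We check the hypotheses of Theorem 3.1 for $\mu=\mu_0$ and $\eta=\eta_0$.

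(a) Fix $n$ and $m$. In the model just before the step $\mathbb C(\mu_n,\mu_{n+1})$, the relation $AH(\mu_{n+1},\eta_{m+1})$ still holds. Let $\mathbb R$ be the part of the iteration strictly between that step and the step $\mathbb C(\eta_m,\eta_{m+1})$. It is $\mu_{n+1}$-directed closed and has size at most $\eta_m$. By Theorem 4.1(2), $D(\mu_n,\eta_m)$ holds after the latter step. The rest of the iteration adds no $\eta_m$-sequences, so it holds in $W$.

(b) Fix $k$, and let $\sigma$ be the cardinal predecessor of $\mu_k$; thus $\sigma=\rho^+$ if $k=0$. Put $\theta=J(\sigma)$. Then $\theta$ is regular, $\theta>\rho^*$ and $\theta^+=\eta_k$. Let $X_*=\mathrm{ran}(J)\prec H(\gamma^*)$ and $z=J[\sigma]=X_*\cap\theta$.

Since $|z|=\sigma<\rho^*$ and $z\cap\rho^*=\rho$, the set $z$ belongs to every club subset of $[\theta]^{<\rho^*}$ in $X_*$. By Lemma 3.1, $X_*(z)$ has a generic for $\mathrm{Col}(\mu_k,\eta_k)$. For $i\ge k$ we have $X_*\cap\eta_i=J[\mu_i]$, so $|X_*(z)\cap\eta_i|=\mu_i$ by Lemma 2.1. For $0<\alpha<\mu_k$, take a surjection $b:\sigma\to\alpha$ in the domain of $J$. Then $J(b)[z]=J[\alpha]$ belongs to $X_*(z)$ and has order type $\alpha$. Hence $\mu_k\subseteq X_*(z)$.

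Thus $X=X_*(z)\cap H(\chi)$ is a model with the properties listed in (b). If some element of $H(\chi)$ belonged to no such model, then by elementarity there would be such an element in $X_*(z)$. It would belong to $X$, which is absurd. So (b) holds.

Finally force over $W$ with $\mathrm{Col}(\omega,\mu_0)$. GCH is preserved. By Theorem 3.1, $S_f$ is stationary for every admissible $f$. By Proposition 2.1 it is stationary for no other $f$. $\square$

**Proof of Corollary 5.1.** For (1), extend $f$ by the identity on $n^*+1$. The result is admissible, and a model with this pattern includes $\aleph_{n^*}$. In (2), $s$ is itself admissible. In both cases the cardinalities are given by Proposition 2.1. For (3), apply (2) to $s(n)=\max(0,n-d)$ for $d\ge1$. The case $d=1$ is the infinite Chang conjecture. In general we get substructures of size $\aleph_\omega$ which meet $\aleph_d$ in a countable set, and this is the Rowbottom property. $\square$

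**Concluding Remarks.**

1. Both hypotheses from [ACW] mentioned in §1 hold in our model. By [ACW] and [A], either of them implies that $0^\P$ exists. There is a wide gap between this lower bound and a huge cardinal.

2. Theorem 5.1 prescribes only the cofinality of $\sup(x\cap\aleph_n)$. For unbounded $f$, we have not determined for which stationary sets $S_n\subseteq\aleph_n\cap\mathrm{cof}(\aleph_{f(n)})$ one can require in addition that $\sup(x\cap\aleph_n)\in S_n$.
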